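\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\one{\mathbf{1}}
\def\bX{\mathbf{X}}
\def\cM{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Quasi-stationary behavior and exact small ball asymptotics for fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We find the exact tail of the exit time $\tau$ of a $d$-dimensional fractional Brownian motion $B$ from an arbitrary bounded
  domain. For every Hurst index $H\in(0,1)$, it is $\PP(t<\tau)\sim c\,t^{-d(H-1/2)^2/2}e^{-\lambda t}$. In dimension one, this gives
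  $$
  \PP\Big(\sup_{[0,1]}|B|\leq\varepsilon\Big)\sim c\,\varepsilon^{(H-1/2)^2/(2H)}\exp\big(-\kappa\,\varepsilon^{-1/H}\big),
  $$
  where only the logarithmic asymptotics was known for $H\neq1/2$. We also prove that the conditioned process has a Yaglom limit and
  a $Q$-process, with convergence in total variation. The proof carries the coupling approach to quasi-stationarity of Champagnat and
  Villemonais over to processes with long memory. It also applies to Riemann--Liouville processes of any order and to iterated
  integrals of fractional Brownian motion, and it yields an explicit integral test in Chung's law of the iterated logarithm.
\end{abstract}

\noindent\textit{Keywords:} fractional Brownian motion; small ball probability; exit time; quasi-stationarity; Yaglom limit;
$Q$-process; coupling; Riemann--Liouville process.

\medskip\noindent\textit{2020 Mathematics Subject Classification.} Primary: 60G22; 60G15; 60F99. Secondary: 60J25; 60B10; 60F15.

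\section{Introduction}
\label{sec:intro}

This article deals with the long time behavior of fractional Brownian motion killed when it leaves a bounded domain. Let $B$ be a
process in $\RR^d$ whose coordinates are independent centered Gaussian processes with covariance
$\frac12(t^{2H}+r^{2H}-|t-r|^{2H})$, where $H\in(0,1)$. Let $D\subset\RR^d$ be bounded, open and connected, let $x\in D$, and set
$$
\tau:=\inf\{t\geq0: x+B_t\notin D\}.
$$
A \emph{Yaglom limit} is a limit as $t\to\infty$ of the law of the process seen from time $t$, given $\{t<\tau\}$. The
\emph{$Q$-process} is the limit, under the same conditioning, of the process seen from time $0$. Our aim is to construct these two
objects and to find an equivalent of $\PP(t<\tau)$.

When $d=1$, $D=(-1,1)$ and $x=0$, the last question is, by self-similarity, the \emph{small ball problem} for the uniform norm
(see~\cite{li-shao} for a survey). For $H=1/2$, it is solved by an eigenfunction expansion~\cite{chung}. For $H\neq1/2$, the process
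is not Markov and there is no such expansion. The order of the logarithm of the small ball probability was found
in~\cite{shao,monrad-rootzen}, and Li and Linde~\cite{li-linde} proved in 1998 that, for some $\kappa\in(0,\infty)$,
\begin{equation}
  \label{eq:li-linde}
  \PP\Big(\sup_{[0,1]}|B|\leq\varepsilon\Big)=\exp\big(-(\kappa+o(1))\,\varepsilon^{-1/H}\big)\quad\text{as }\varepsilon\to0.
\end{equation}
This was extended to many other norms in~\cite{lifshits-simon}. Sharper asymptotics are available for the $L^2$
norm~\cite{chigansky-kleptsyna}, where the problem reduces to the spectrum of the covariance operator. To our knowledge, finding an
equivalent of the probability in~\eqref{eq:li-linde} has remained open for every $H\neq1/2$.

We prove that, for all $H\in(0,1)$, all $d\geq1$ and all $D$ as above, there are $\lambda>0$ and $c(x)>0$ such that
\begin{equation}
  \label{eq:main}
  \PP(t<\tau)\sim c(x)\;t^{-\frac d2\left(H-\frac12\right)^2}\,e^{-\lambda t}\quad\text{as }t\to\infty.
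\end{equation}
Thus the tail of $\tau$ is purely exponential only in the Brownian case. The exponent of the correction is explicit and does not
depend on the domain. No convexity, symmetry or boundary regularity of $D$ is needed. We also obtain the Yaglom limit and the
$Q$-process, and the analogous results for Riemann--Liouville processes and for iterated integrals of $B$.

Our starting point is the method by which Champagnat and Villemonais~\cite{cv-killing} treat one-dimensional diffusions with killing
without spectral theory. They first show that the process \emph{comes down from infinity before killing}. From this, they deduce by
coupling the two conditions of~\cite{cv-ptrf}: conditioned laws started from different points have a common part~(A1), and no
starting point survives much better than a fixed initial distribution~(A2). We apply this scheme to the Markov process formed by the
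whole past of the path together with the prediction of its future. This process comes down from infinity before killing in a
suitable sense, and it satisfies~(A2). It cannot satisfy~(A1), because it records its initial past forever. We can only make two
copies agree from some time on, and keeping them together requires a drift that acts up to the time horizon.

The new ingredient controls the cost of such drifts. On the event of survival, the driving noise is a fractional derivative of a
bounded path. Hence the Wiener integral of a slowly varying drift stays of order one, uniformly in the horizon, although this event
is exponentially rare. The same estimate explains the power of $t$ in~\eqref{eq:main}. Fractional Brownian motion is a
Riemann--Liouville process with an independent drift $b$ of size $t^{-1/2}$, and the only part of the Cameron--Martin density of $b$
which is not of order one is $\exp(-\frac12\int^t|b|^2)$.

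Section~\ref{sec:construction} defines the processes and their Markovian description. The main results are stated in
Section~\ref{sec:results}. Section~\ref{sec:examples} applies them to small balls and to Chung's law of the iterated logarithm, and
discusses related work. Section~\ref{sec:tools} contains the estimate on drifts and the property of coming down from infinity. The
main results are proved in Section~\ref{sec:proofs}.

\section{Fractional processes with killing}
\label{sec:construction}

We work with a two-parameter family of processes which contains fractional Brownian motion. Fix $H>0$ and $a\in(-1/2,1/2)$, and set
$$
s:=H+\tfrac12,\qquad q:=\lfloor s\rfloor+1,\qquad g(t):=\frac{t^{s-1}}{\Gamma(s)}\one_{t>0}.
$$
Functions defined on the positive half-line are extended by $0$. We fix a smooth function $\chi:\RR\to[0,1]$, equal to $1$ on
$(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. The letters $c,C$ denote positive constants whose values may vary.

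Let $W$ and $\widetilde W$ be independent standard Brownian motions in $\RR^d$, and let $(\cF_t)$ be the filtration of $W$. We define
\begin{equation}
  \label{eq:def-Z}
  R_t:=\int_0^tg(t-u)\,dW_u,\qquad b(t):=\frac{\sin\pi a}{\pi}\int_0^\infty\frac{(u/t)^a}{t+u}\,d\widetilde W_u,\qquad Z:=R+g*b.
\end{equation}
The continuous process $R$ is the \emph{Riemann--Liouville process} of index $H$.

\begin{prop}
  \label{prop:Z}
  \begin{description}
  \item[\textmd{(i)}] The coordinates of $(e^{r/2}b(e^r))_{r\in\RR}$ are independent smooth stationary Gaussian processes. Their
    covariance function $\rho$ decays exponentially, and
    \begin{equation}
      \label{eq:spectral}
      \widehat\rho(\xi):=\int_\RR e^{-i\xi r}\rho(r)\,dr=\frac{\sin^2\pi a}{\cosh^2\pi\xi-\sin^2\pi a}.
    \end{equation}
    Almost surely, for all $j\geq0$,
    \begin{equation}
      \label{eq:size-b}
      \sup_{t>0}\frac{t^{1/2+j}\,|b^{(j)}(t)|}{1+|\log t|}<\infty.
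    \end{equation}
  \item[\textmd{(ii)}] The process $Z$ is continuous and $H$-self-similar. If $a=0$, then $Z=R$. If $H=a+1/2+n$ for an integer
    $n\geq0$, then $Z$ is a constant multiple of the $n$-fold integral of a fractional Brownian motion of index $a+1/2$.
  \end{description}
\end{prop}

\begin{proof}
  The change of variables $u=e^v$ shows that $e^{r/2}b(e^r)$ is the convolution of a white noise with
  $$
  h(r)=\frac{\sin\pi a}{\pi}\,\frac{e^{-ar}}{2\cosh(r/2)},\qquad\text{for which}\qquad\widehat h(\xi)=\frac{\sin\pi a}{\cos\pi(a+i\xi)}.
  $$
  The function $h$ and its derivatives decay exponentially, and $\widehat\rho=|\widehat h|^2$. By the Borel--Cantelli lemma, a
  continuous stationary Gaussian process is a.s.\ $O(1+|r|)$. This proves~(i).

  By~\eqref{eq:size-b} and since $s>1/2$, the function $g*b$ is continuous and vanishes at $0$. Self-similarity holds because $b$
  scales like white noise. If $H=a+1/2$, then $g(t)=t^a/\Gamma(a+1)$. Cauchy's formula for the function $u\mapsto(1+t/u)^a-1$, which
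  is holomorphic outside $[-t,0]$ and vanishes at infinity, gives
  $$
  \frac{\sin\pi a}{\pi}\int_0^t(t-r)^a\,\frac{(u/r)^a}{r+u}\,dr=(t+u)^a-u^a,\quad\forall t,u>0.
  $$
  By the stochastic Fubini theorem, $g*b(t)=\int_0^\infty(g(t+u)-g(u))\,d\widetilde W_u$. Hence~\eqref{eq:def-Z} is the
  representation of fractional Brownian motion of Mandelbrot and Van Ness~\cite{mvn}. Finally, increasing $H$ by $1$ replaces $g$,
  and therefore $Z$, by its primitive.
\end{proof}

We now describe $R$ as a Markov process, by recording the prediction of its future. This device is standard for Volterra processes
(see e.g.~\cite{viens-zhang}). Let $k$ be the $q$-th distributional derivative of $t^{q-s-1}\one_{t>0}/\Gamma(q-s)$, so that
convolution with $k$ is the fractional derivative of order $s$. The distribution $k$ is supported in $[0,\infty)$, is homogeneous of
degree $-s-1$, coincides on $(0,\infty)$ with a constant multiple of $t^{-s-1}$, and satisfies $k*g=\delta_0$. It is the sum of an
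integrable function and of a compactly supported distribution of order at most $q$. Therefore, if $f$ is bounded on every half-line
$(-\infty,t]$, the distribution $k*f$ is well defined by
\begin{equation}
  \label{eq:duality}
  \langle k*f,\varphi\rangle=\int_\RR f\cdot(\check k*\varphi),\qquad\check k(t):=k(-t).
\end{equation}
By homogeneity, $k*1=0$. Moreover $k*R=\dot W$.

A \emph{state} is a continuous function $m:\RR\to\RR^d$ such that $m(t)\in D$ for all $t\leq0$, and such that $k*m$ is the
derivative of a continuous function which is constant on $[0,\infty)$. We denote by $\cM$ the set of states, with the $\sigma$-field
generated by the evaluations. Each $x\in D$ is identified with a constant state. Under $\PP_m$, we set
$$
X:=m+R,\qquad\tau:=\inf\{t\geq0:X_t\notin D\},\qquad\bX_t:=X_{t+\cdot}-R^{(t)},
$$
where $R^{(t)}$ is the Riemann--Liouville process built on $W_{t+\cdot}-W_t$. Equivalently,
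$\bX_t(r)=m(t+r)+\int_0^tg(t+r-u)\,dW_u$. So $\bX_t$ is $\cF_t$-measurable, it coincides with $X_{t+\cdot}$ on $(-\infty,0]$, and it
a.s.\ belongs to $\cM$ on $\{t<\tau\}$. Since $R^{(t)}$ is independent of $\cF_t$, the process $\bX$ has the Markov property at
deterministic times, and
$$
P_t\Phi(m):=\EE_m[\Phi(\bX_t);\,t<\tau]
$$
defines a semigroup on the bounded measurable functions on $\cM$. We write $p_t:=\|P_t1\|_\infty$, with $p_t=1$ for $t\leq0$.

Each $\varphi\in C_c^\infty(0,\infty)$ equals $g*(k*\varphi)$. Hence the support of $R$ in $C([0,t],\RR^d)$ consists of all the
paths starting from $0$. In particular, $P_t1(m)>0$ for all $m\in\cM$.

We write $\PP_m^\beta$ and $P_t^\beta$ for the objects obtained by replacing $W$ with $W+\int_0^\cdot\beta$. A \emph{drift} is a
smooth function $\beta:[0,\infty)\to\RR^d$. For a drift, the Cameron--Martin formula reads
\begin{equation}
  \label{eq:CM}
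  P_t^\beta\Phi(m)=e^{-\frac12\int_0^t|\beta|^2}\,\EE_m\Big[e^{\int_0^t\beta\cdot dW}\,\Phi(\bX_t);\,t<\tau\Big].
\end{equation}
The next proposition shows that predictions are smooth, and that the remote past acts as a small drift.

\begin{prop}
  \label{prop:states}
  There are constants $C_j$, $j\geq0$, with the following properties.
  \begin{description}
  \item[\textmd{(i)}] Every $m\in\cM$ is smooth on $(1/4,\infty)$, and $\sup_{[1/2,2]}|m^{(j)}|\leq C_j(1+\sup_{[0,1]}|m|)$.
  \item[\textmd{(ii)}] If $m,m'\in\cM$ coincide on $[-L,0]$, where $L\geq1$, then $m'=m+g*\beta$ on $[-L,\infty)$ for a drift
    $\beta$ such that $|\beta^{(j)}(t)|\leq C_j(t+L)^{-s-j}$ for all $t\geq0$.
  \end{description}
\end{prop}

\begin{proof}
  Let $g_0(t):=\chi(4t)g(t)$ and $\phi:=k*(g-g_0)=\delta_0-k*g_0$. The first expression shows that $\phi$ is smooth and supported in
  $[1/8,\infty)$. The second one shows that $\phi^{(j)}(t)=O(t^{-s-1-j})$ at infinity. Since $k*m$ vanishes on $(0,\infty)$, the
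  function $m-\phi*m=g_0*(k*m)$ vanishes on $(1/4,\infty)$. Therefore
  $$
  |m^{(j)}(t)|\leq\|\phi^{(j)}\|_{L^1}\sup_{(-\infty,t-1/8]}|m|,\quad\forall t>1/4.
  $$
  As $D$ is bounded, (i) follows by applying this inequality a finite number of times.

  For~(ii), write $v:=m'-m=v_-+v_+$, with $v_-=v\one_{(-\infty,-L]}$ and $v_+=v\one_{[0,\infty)}$. On $(-L,\infty)$, the distribution
  $k*v_-$ is a constant multiple of the smooth function $\int_{-\infty}^{-L}(t-u)^{-s-1}v(u)\,du$. Hence
  $\beta:=-(k*v_-)\one_{[0,\infty)}$ satisfies the stated bounds. The distribution $k*v_+-\beta=k*v-k*v_--\beta$ is supported in
  $\{0\}$, and near $0$ it is the derivative of a continuous function. It is therefore zero, and $v_+=g*\beta$.
\end{proof}

\section{Quasi-stationary behavior of fractional processes}
\label{sec:results}

Throughout, $D$ is any nonempty bounded connected open subset of $\RR^d$.

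\subsection{Convergence of the killed semigroup}

The dependence of a bounded measurable function $\Phi:\cM\to\RR$ on the remote past is measured by
$$
\osc_L\Phi:=\sup\{|\Phi(m)-\Phi(m')|:\ m=m'\text{ on }[-L,0]\}.
$$
Let $\cL$ be the space of those $\Phi$ for which
$$
\|\Phi\|_\cL:=\|\Phi\|_\infty+\sup_{L\geq1}L^H\osc_L\Phi<\infty.
$$

\begin{thm}
  \label{thm:semigroup}
  Let $H>0$. There exist $\lambda\in(0,\infty)$, a positive function $\eta\in\cL$, a positive linear form $\alpha$ on $\cL$ and a
  constant $C$ such that
  \begin{equation}
    \label{eq:semigroup}
    \big\|e^{\lambda t}P_t\Phi-\alpha(\Phi)\,\eta\big\|_\infty\leq C\Big(\frac{\log t}{t}\Big)^H\|\Phi\|_\cL,
    \quad\forall\Phi\in\cL,\ \forall t\geq2.
  \end{equation}
  Moreover $\alpha(1)=\alpha(\eta)=1$. For all $t\geq0$, the operator $P_t$ preserves $\cL$, and $P_t\eta=e^{-\lambda t}\eta$ and
  $\alpha\circ P_t=e^{-\lambda t}\alpha$.
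\end{thm}

The last identity is the quasi-stationarity of $\alpha$. Any bounded measurable function $\Phi$ of $m|_{[-L,0]}$ satisfies
$\|\Phi\|_\cL\leq(1+2L^H)\|\Phi\|_\infty$. So~\eqref{eq:semigroup} implies that the law of $(X_{t+r})_{-L\leq r\leq0}$ given
$\{t<\tau\}$ converges in total variation, for every $L$. The limits are consistent. They define a probability measure on
$C((-\infty,0],D)$, which we also call $\alpha$.

\subsection{Survival probability, Yaglom limit and $Q$-process}

\begin{thm}
  \label{thm:main}
  Let $H>0$, $|a|<1/2$ and $x\in D$. Let $\tau^Z$ be the exit time of $x+Z$ from $D$, and let $\lambda$ and $\alpha$ be as in
  Theorem~\ref{thm:semigroup}.
  \begin{description}
  \item[\textmd{(i) Survival probability.}] There exists $c(x)\in(0,\infty)$ such that
    $$
    \PP(t<\tau^Z)\sim c(x)\,t^{-da^2/2}\,e^{-\lambda t}\quad\text{as }t\to\infty.
    $$
  \item[\textmd{(ii) Yaglom limit and $Q$-process.}] There exists a probability measure $\QQ_x$ on $C([0,\infty),D)$ such that, for
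    every $L\geq1$, the law of
    $$
    \big((x+Z_r)_{0\leq r\leq L},\ (x+Z_{t+r})_{-L\leq r\leq0}\big)
    $$
    given $\{t<\tau^Z\}$ converges in total variation, as $t\to\infty$, to the corresponding marginal of $\QQ_x\otimes\alpha$.
  \end{description}
\end{thm}

In particular, the rate $\lambda$ and the Yaglom limit $\alpha$ depend neither on $x$ nor on $a$. By Proposition~\ref{prop:Z},
formula~\eqref{eq:main} is the case $a=H-1/2$, up to a dilation of $D$. Both theorems are proved in Section~\ref{sec:proofs}.

\section{Examples and comparison with earlier work}
\label{sec:examples}

\subsection{On small ball probabilities}

\begin{prop}
  \label{prop:small-ball}
  Let $H>0$ and $|a|<1/2$, let $|\cdot|_*$ be a norm on $\RR^d$, and let $\lambda$ be the rate associated with its open unit ball.
  Then, for some $c\in(0,\infty)$,
  $$
  \PP\Big(\sup_{[0,1]}|Z|_*\leq\varepsilon\Big)\sim c\,\varepsilon^{da^2/(2H)}\exp\big(-\lambda\,\varepsilon^{-1/H}\big)
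  \quad\text{as }\varepsilon\to0.
  $$
  If $a=0$, the relative error is $O(\varepsilon|\log\varepsilon|^H)$.
\end{prop}

\begin{proof}
  By self-similarity, $\PP(\sup_{[0,1]}|Z|_*<\varepsilon)=\PP(\varepsilon^{-1/H}<\tau^Z)$, with $x=0$. We apply
  Theorem~\ref{thm:main}, or~\eqref{eq:semigroup} with $\Phi=1$ if $a=0$. The equivalent is continuous in $\varepsilon$, so the
  strict inequality may be replaced with a weak one.
\end{proof}

\noindent\textbf{Example 1.} For one-dimensional fractional Brownian motion, with $\kappa$ as in~\eqref{eq:li-linde},
\begin{equation}
  \label{eq:small-ball-fbm}
  \PP\Big(\sup_{[0,1]}|B|\leq\varepsilon\Big)\sim c\,\varepsilon^{(H-1/2)^2/(2H)}\exp\big(-\kappa\,\varepsilon^{-1/H}\big).
\end{equation}

\medskip\noindent\textbf{Example 2.} For the Riemann--Liouville process there is no power of $\varepsilon$, whatever $H>0$. Li and
Linde~\cite{li-linde} showed that $R$ and the fractional Brownian motion $Z$ have the same logarithmic small ball asymptotics. We see
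that the ratio of the two probabilities nevertheless tends to $0$ when $H\neq1/2$, at an explicit polynomial rate.

\medskip\noindent\textbf{Example 3.} For the $n$-fold integral of a one-dimensional fractional Brownian motion of index $h$, the
equivalent is $c\,\varepsilon^{(h-1/2)^2/(2h+2n)}\exp(-\kappa'\varepsilon^{-1/(h+n)})$. For $h=1/2$, this refines the logarithmic
results of~\cite{khoshnevisan-shi,chen-li}. The case $h=1/2$, $n=1$ belongs to the quasi-stationary theory of the Langevin
process~\cite{lrr}.

\subsection{Application to Chung's law of the iterated logarithm}

Let $d=1$ and let $F(\varepsilon)$ be the probability in~\eqref{eq:small-ball-fbm}. Talagrand~\cite{talagrand} proved the following
for a positive nondecreasing function $f$ on $[1,\infty)$ such that $f(t)/t^H$ is bounded: almost surely
$\sup_{[0,t]}|B|\geq f(t)$ for all large $t$, if and only if
$$
\int_1^\infty f(t)^{-1/H}F\big(f(t)/t^H\big)\,dt<\infty.
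$$
Near the critical function, \eqref{eq:li-linde} does not decide whether this integral converges.
Inserting~\eqref{eq:small-ball-fbm} gives the explicit analogue of Chung's test~\cite{chung}.

\begin{prop}
  Let $v$ be a positive function on $[1,\infty)$ such that $v(t)\to\infty$ and $t/v(t)$ is nondecreasing. Then, almost surely
  $\sup_{[0,t]}|B|\geq(t/v(t))^H$ for all large $t$, if and only if
  $$
  \int_1^\infty v(t)^{1-(H-1/2)^2/2}\,e^{-\kappa v(t)}\,\frac{dt}{t}<\infty.
  $$
\end{prop}

For instance, if $\kappa v(t)=\log\log t+\theta\log\log\log t$ for large $t$, the condition is $\theta>2-(H-1/2)^2/2$.

\subsection{On related results and methods}

The quantity $(H-1/2)^2$ already appears in the eigenvalue and $L^2$ small ball asymptotics of Chigansky and
Kleptsyna~\cite{chigansky-kleptsyna}. It is also the Fisher--Hartwig exponent (see~\cite{bottcher-silbermann}) of the covariance
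determinant of fractional Gaussian noise. These facts suggest the exponent in~\eqref{eq:main}, but they are not used in the proof.

The surviving distribution of fractional Brownian motion in an interval was studied heuristically and numerically in~\cite{zrm}.
Logarithmic asymptotics for exit times from parabolic domains are given in~\cite{aurzada-lifshits}. The exit from a half-line is a
different, scale invariant problem, in which the survival probability decays polynomially. For it we refer
to~\cite{molchan,abk} and to the recent sharp asymptotics of~\cite{monch}.

Besides~\cite{cv-killing,cv-ptrf}, our proof draws on the following ideas. Sets whose complement is left faster than the process is
killed are used in~\cite{cv-general}. Hairer~\cite{hairer} couples equations driven by fractional noise, without conditioning, by
compensating the difference of the pasts with a drift. Oscillations such as $\osc_L$ come from the theory of transfer operators of
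Ruelle~\cite{ruelle} and Walters~\cite{walters}. The martingale argument in Step~4 of Section~\ref{sec:proof-semigroup} is in the
spirit of the zero--two law~\cite{derriennic}.

We do not compute $\lambda$ or $c(x)$, and we give no rate of convergence when $a\neq0$.

\section{On drifts and on coming down from infinity before killing}
\label{sec:tools}

This section contains the two estimates on which the proofs rest. Since $s>1/2$, we can fix $\sigma$ such that
$$
\max(0,1-s)<\sigma<1/2.
$$
For a drift $\beta$, we set
$$
\|\beta\|:=\max_{0\leq j\leq q}\,\sup_{t\geq0}\,(1+t)^{\sigma+j}|\beta^{(j)}(t)|.
$$
A drift of finite norm need not be square integrable. Still, on the event of survival, its Wiener integral is of order $\|\beta\|$.

\begin{prop}
  \label{prop:drift}
  There are $c,C>0$ such that, for all $m\in\cM$, all $t,y\geq0$ and all drifts with $\|\beta\|<\infty$,
  \begin{equation}
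    \label{eq:tail}
    \PP_m\Big(\Big|\int_0^t\beta\cdot dW\Big|>y\|\beta\|,\ t<\tau\Big)\leq Ce^{-cy^2}p_{t-1},
  \end{equation}
  and, for all bounded measurable $\Phi$,
  \begin{equation}
    \label{eq:small-drift}
    \big\|e^{\frac12\int_0^t|\beta|^2}P_t^\beta\Phi-P_t\Phi\big\|_\infty\leq C\|\beta\|e^{C\|\beta\|^2}\,\|\Phi\|_\infty\,p_{t-1}.
  \end{equation}
  Moreover, for all $A,\delta>0$, there exists $C_{A,\delta}$ such that, whenever $\|\beta\|\leq A$ and $0\leq\Phi\leq1$,
  \begin{equation}
    \label{eq:large-drift}
    P_t^\beta\Phi\leq C_{A,\delta}\,P_t\Phi+\delta\,p_{t-1},\quad\forall t\geq0.
  \end{equation}
\end{prop}

\begin{proof}
  For $t\leq2$, the integral is Gaussian with variance at most $2\|\beta\|^2$, and $p_{t-1}\geq p_1>0$. So we may assume that
  $t>2$ in~\eqref{eq:tail}.

  Let $\varphi$ be a smooth function supported in an interval of length $\ell$, with $|\varphi^{(j)}|\leq A\ell^{-j}$ for $j\leq q$.
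  Then
  \begin{equation}
    \label{eq:bump}
    \|\check k*\varphi\|_{L^1}\leq CA\,\ell^{1-s}.
  \end{equation}
  For $\ell=1$, this follows from the decomposition of $k$ given before~\eqref{eq:duality}. The general case follows by homogeneity.

  Set $\psi(r):=(1-\chi(r))(1-\chi(t-r))$. This function is supported in $[1/2,t-1/2]$ and equals $1$ on $[1,t-1]$. Take a smooth
  partition of unity adapted to the dyadic values of $1+\min(r,t-r)$. It gives a decomposition $\psi\beta=\sum_i\varphi_i$, where
  $\varphi_i$ is supported in an interval of length $\ell_i\in\{1,2,4,\ldots\}$, each length occurs a bounded number of times, and
  $|\varphi_i^{(j)}|\leq C\|\beta\|\ell_i^{-\sigma-j}$ for $j\leq q$. By~\eqref{eq:bump} and since $\sigma>1-s$,
  $$
  \|\check k*(\psi\beta)\|_{L^1}\leq C\|\beta\|\sum_{n\geq0}2^{n(1-s-\sigma)}\leq C\|\beta\|.
  $$
  Now $k*X=\dot W$ on $(0,\infty)$, and $\check k*(\psi\beta)$ is supported in $(-\infty,t]$. On $\{t<\tau\}$, the path $X$ stays in
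  the bounded set $D$ on this whole half-line. Hence, by~\eqref{eq:duality},
  $$
  \Big|\int_0^t\psi\beta\cdot dW\Big|=\Big|\int_\RR X\cdot\big(\check k*(\psi\beta)\big)\Big|\leq C\|\beta\|
  \quad\text{a.s.\ on }\{t<\tau\}.
  $$
  The remainder $\int_0^t(1-\psi)\beta\cdot dW$ is the sum of a Wiener integral $I_1$ over $[0,1]$ and of a Wiener integral $I_2$
  over $[t-1,t]$. Both have variance at most $\|\beta\|^2$. For $i=1,2$,
  $$
  \PP_m(|I_i|>y\|\beta\|,\ t<\tau)\leq2e^{-y^2/2}p_{t-1}.
  $$
  For $I_1$ this is the Markov property at time $1$, and $I_2$ is independent of $\{t-1<\tau\}$. This proves~\eqref{eq:tail}.

  Let $I:=\int_0^t\beta\cdot dW$. Inequality~\eqref{eq:small-drift} follows from~\eqref{eq:CM}, \eqref{eq:tail} and
  $|e^I-1|\leq|I|e^{|I|}$. For~\eqref{eq:large-drift}, we write
  $P_t^\beta\Phi(m)\leq e^{yA}P_t\Phi(m)+\EE_m[e^I;\,I>yA,\,t<\tau]$, and we use~\eqref{eq:tail} to choose $y$.
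\end{proof}

We call a set $K\subset\cM$ \emph{regular} if $K=\{m\in\cM:m|_{[0,1]}\in\cC\}$, where $\cC$ is a compact subset of $C([0,1],\RR^d)$
whose elements all start in $D$. Every state belongs to a regular set, and finite unions of regular sets are regular. A state plays
the role of a point near infinity if its present position is close to $\partial D$, or if its prediction is large or rough. The next
result is our form of the property of coming down from infinity before killing of~\cite{cv-killing}.

\begin{thm}
  \label{thm:cdfi}
  For every $\delta>0$, there exists a regular set $K_\delta$ such that
  \begin{equation}
    \label{eq:cdfi}
    \PP_m(1<\tau,\ \bX_1\notin K_\delta)\leq\delta,\quad\forall m\in\cM.
  \end{equation}
  In addition, for every regular set $K$, there is a regular set $K^+$ containing all the states which coincide on $[-1,0]$ with an
  element of $K$.
\end{thm}

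\begin{proof}
  Choose $A$ such that $\PP(\sup_{[0,1]}|R|>A)\leq\delta$. If $\sup_{[0,1]}|m|>A+\sup_{z\in D}|z|$, then $\PP_m(1<\tau)\leq\delta$.
  Otherwise, Proposition~\ref{prop:states}(i) shows that $m(1+\cdot)$ lies in a fixed compact subset of $C([0,1],\RR^d)$. The law of
  the continuous process $\bX_1-m(1+\cdot)$ does not depend on $m$. So $\bX_1|_{[0,1]}$ lies in a fixed compact set with probability
  at least $1-\delta/2$. Finally, the density of $\bX_1(0)=X_1$ is bounded uniformly in $m$. Hence there is a compact set
  $D'\subset D$ such that $\PP_m(X_1\in D\setminus D')\leq\delta/2$ for all $m$. This proves~\eqref{eq:cdfi}.

  The last claim follows from Proposition~\ref{prop:states}(ii) with $L=1$. Indeed, the functions $g*\beta$ with $|\beta|\leq C_0$
  vanish at $0$ and are equicontinuous on $[0,1]$.
\end{proof}

\section{Proofs of the results of Section~\ref{sec:results}}
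\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:semigroup}}
\label{sec:proof-semigroup}

There are five steps. The first one is a coupling which replaces condition~(A1) of~\cite{cv-ptrf,cv-killing}, and the second one
establishes~(A2). The third one bounds the influence of the remote past. These are combined in the fourth step into a contraction
estimate, which is iterated in the last step. We fix a point $x\in D$.

\medskip\noindent\textit{Step 1: coupling of two processes started in a regular set.}\\
Let $K$ be regular and let $\delta>0$. We show that there exists $C_{K,\delta}$ with the following property. Let $t\geq2$, and let
$\Phi,\Phi':\cM\to[0,1]$ be measurable functions such that $\Phi(\mu)\leq\Phi'(\mu')$ whenever $\mu=\mu'$ on $[1-t,0]$. Then
\begin{equation}
  \label{eq:A1}
  P_t\Phi(m)\leq C_{K,\delta}\,P_t\Phi'(m')+\delta\,p_{t-1},\quad\forall m,m'\in K.
\end{equation}

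Let $X=m+R$, and consider on $[0,1]$ the path $w:=R+\chi m'+(1-\chi)m$. It goes from $m'(0)$ to $X_1$. We use the regularity of
$K$, the tightness of $R$ and the bound on the density of $X_1$. They give a compact set $\cC$ of paths with both endpoints in $D$,
independent of $m,m'\in K$, such that the event $E:=\{X_1\in D,\ w\notin\cC\}\in\cF_1$ has probability at most $\delta/2$.

Since $D$ is connected, the endpoints of any $w\in\cC$ are joined by a path $\widetilde w$ in $D$. The difference $\widetilde w-w$
vanishes at $0$ and $1$, so it is a uniform limit of functions of $C_c^\infty(0,1)$. Since $D$ is open, there is
$\varphi\in C_c^\infty(0,1)$ such that $w+\varphi$ stays in $D$, and the same $\varphi$ works in a neighborhood of $w$. By
compactness, finitely many functions $\varphi_1,\ldots,\varphi_n$ suffice for all $w\in\cC$.

Set $f_i:=(1-\chi)(m-m')+\varphi_i$ and $\beta_i:=k*f_i$. The function $f_i$ is smooth and supported in $(0,\infty)$, so $\beta_i$
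is a drift and $f_i=g*\beta_i$. On $[0,2]$, the derivatives of $\beta_i$ up to order $q$ are controlled by those of $f_i$ up to
order $2q$. These are bounded by Proposition~\ref{prop:states}(i). On $[2,\infty)$, we have $\beta_i=k*(\varphi_i-\chi(m-m'))$. The
function in parentheses is bounded and supported in $(-\infty,1]$, so $|\beta_i^{(j)}(r)|\leq Cr^{-s-j}$ for $r\geq2$. Hence
$\|\beta_i\|\leq A$, for some $A$ depending only on $K$ and $\delta$.

The process started from $m'$ with drift $\beta_i$ is $m'+R+f_i$. It equals $w+\varphi_i$ on $[0,1]$ and $X$ on $[1,\infty)$. So,
on $\{t<\tau\}\setminus E$, at least one of these $n$ processes survives up to time $t$, and its state at time $t$ coincides with
$\bX_t$ on $[1-t,0]$. By the Markov property at time $1$, $\PP_m(E,\,t<\tau)\leq\frac\delta2p_{t-1}$. Therefore
$$
P_t\Phi(m)\leq\sum_{i=1}^nP_t^{\beta_i}\Phi'(m')+\frac\delta2\,p_{t-1}.
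$$
We obtain~\eqref{eq:A1} by applying~\eqref{eq:large-drift} with $\delta/(2n)$ in place of $\delta$.

\medskip\noindent\textit{Step 2: comparison of survival probabilities.}\\
We show that there are $\lambda\in(0,\infty)$ and $C$ such that, for every regular set $K$,
\begin{equation}
  \label{eq:A2}
  1\leq e^{\lambda t}p_t\leq C\quad\forall t\geq0,\qquad\text{and}\qquad\inf_{t\geq0}\,\inf_{m\in K}e^{\lambda t}P_t1(m)>0.
\end{equation}

Since $p_{t+r}\leq p_tp_r$, the limit $\lambda:=-\lim t^{-1}\log p_t$ exists and $p_t\geq e^{-\lambda t}$. The density of $X_t$ is
at most $Ct^{-dH}$, so $p_t\to0$ and $\lambda>0$. For a nonempty regular set $K$, the Markov property gives
$p_{jt}\geq(\inf_KP_t\one_K)^j$ for all $j\geq1$. Hence
\begin{equation}
  \label{eq:super}
  \inf_KP_t\one_K\leq e^{-\lambda t},\quad\forall t>0.
\end{equation}
By~\eqref{eq:cdfi} and since $P_21(x)>0$, there is a regular set $K\ni x$ such that $P_2\one_K(x)>0$. We apply~\eqref{eq:A1} on
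$K^+$, with $t=2$, $\Phi=\one_K$, $\Phi'=\one_{K^+}$ and $\delta=P_2\one_K(x)/2$. This gives $\inf_{K^+}P_2\one_{K^+}>0$, and so
$\lambda<\infty$.

Now let $\delta:=e^{-2\lambda}/8$ and $K:=K_\delta$. Let $n\geq3$ be an integer such that $e^{\lambda n}p_n\geq e^{\lambda j}p_j$
for all integers $0\leq j\leq n$. Then $\delta p_{n-1}\leq\delta p_{n-2}\leq p_n/8$. Choose $m$ with $P_n1(m)\geq p_n/2$.
By~\eqref{eq:cdfi}, each of the events $\{n<\tau,\,\bX_1\notin K\}$ and $\{n<\tau,\,\bX_n\notin K\}$ has probability at most
$\delta p_{n-1}$. Hence $\sup_KP_{n-1}\one_K\geq p_n/4$. Using~\eqref{eq:A1} on $K^+$ and then~\eqref{eq:super}, we get
$$
\frac{p_n}{4}\leq C_{K^+,\delta}\inf_{K^+}P_{n-1}\one_{K^+}+\delta p_{n-2}\leq C_{K^+,\delta}\,e^{-\lambda(n-1)}+\frac{p_n}{8}.
$$
So the record values of the sequence $(e^{\lambda n}p_n)$ are bounded, and hence so is the sequence. As $p_t$ is nonincreasing,
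this proves the first part of~\eqref{eq:A2}.

Finally, let $K$ be any regular set, $m'\in K$, $t\geq2$ and $\delta>0$. By~\eqref{eq:cdfi}, and~\eqref{eq:A1} on $K\cup K_\delta$,
$$
p_{t+1}\leq\delta p_t+\sup_{K_\delta}P_t1\leq2\delta p_{t-1}+C_{K\cup K_\delta,\delta}\,P_t1(m').
$$
By the first part of~\eqref{eq:A2}, we can choose $\delta$ such that $2\delta p_{t-1}\leq p_{t+1}/2$ for all $t\geq2$. This proves
the second part for $t\geq2$, and monotonicity gives it for $t<2$.

From now on we write
$$
U_t:=e^{\lambda t}P_t\qquad\text{and}\qquad\eta_t:=U_t1.
$$
By~\eqref{eq:A2}, the operators $U_t$ are uniformly bounded for $\|\cdot\|_\infty$.

\medskip\noindent\textit{Step 3: influence of the remote past.}\\
We show that, for all bounded measurable $\Phi$, all $t\geq0$ and all $L\geq1$,
\begin{equation}
  \label{eq:memory}
  \osc_L(U_t\Phi)\leq C\big(\osc_{L+t}\Phi+L^{-H}\|\Phi\|_\infty\big).
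\end{equation}
In particular, $\|U_t\Phi\|_\cL\leq C\|\Phi\|_\cL$, with $C$ independent of $t$.

Let $m=m'$ on $[-L,0]$, and let $\beta$ be the drift of Proposition~\ref{prop:states}(ii). The process started from $m'$ and the
process started from $m$ with drift $\beta$ coincide on $[-L,\infty)$. Hence
$$
|P_t\Phi(m')-P_t^\beta\Phi(m)|\leq p_t\osc_{L+t}\Phi.
$$
Moreover $\|\beta\|\leq CL^{\sigma-s}\leq CL^{-H}$ and $\int_0^\infty|\beta|^2\leq CL^{-2H}$. So~\eqref{eq:small-drift} gives
$$
|P_t^\beta\Phi(m)-P_t\Phi(m)|\leq CL^{-H}\|\Phi\|_\infty\,p_{t-1}.
$$
Together with~\eqref{eq:A2}, these two bounds prove~\eqref{eq:memory}.

\medskip\noindent\textit{Step 4: a contraction estimate.}\\
We show that, for every $\varepsilon>0$, there exist $t_0$ and $C_\varepsilon$ such that, for all bounded measurable $\Phi$ and all
$t\geq1$,
\begin{equation}
  \label{eq:contraction}
  \min_{\theta\in\RR}\big\|U_{t_0+t}\Phi-\theta\,\eta_{t_0+t}\big\|_\infty\leq\varepsilon\|\Phi\|_\infty+C_\varepsilon\osc_t\Phi.
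\end{equation}

We may assume that $\|\Phi\|_\infty=1$. Let $\overline\PP_T:=\PP_x(\,\cdot\mid T<\tau)$. By~\eqref{eq:cdfi} and~\eqref{eq:A2}, for
$1\leq r\leq T$,
$$
\overline\PP_T(\bX_r\notin K_\delta)\leq\frac{p_{r-1}\,\delta\,p_{T-r}}{P_T1(x)}\leq C\delta.
$$
So we can fix a regular set $K$ such that $\overline\PP_T(\bX_r\in K)\geq1/2$ for all $1\leq r\leq T$.

Let $n\geq1$ and $L\geq2$ be integers, and set $t_0:=(n+1)L$ and $T:=t_0+t$. Under $\overline\PP_T$, the sequence
$$
M_j:=\overline\EE_T[\Phi(\bX_T)\mid\cF_{jL}]=\frac{U_{T-jL}\Phi(\bX_{jL})}{\eta_{T-jL}(\bX_{jL})},\qquad1\leq j\leq n+1,
$$
is a martingale bounded by $1$. Its increments are orthogonal, so $\overline\EE_T|M_{j+1}-M_j|\leq n^{-1/2}$ for some
$j\in\{1,\ldots,n\}$. Let $r:=T-(j+1)L$, so that $r\geq t$. Given $\bX_{jL}=m'$, the conditional expectation of $|M_{j+1}-M_j|$ is
$$
\frac{U_L\Psi(m')}{\eta_{r+L}(m')},\qquad\text{where}\quad\Psi:=|U_r\Phi-\theta\eta_r|\quad\text{and}\quad
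\theta:=\frac{U_{r+L}\Phi(m')}{\eta_{r+L}(m')}\in[-1,1].
$$
By the choice of $K$, we can therefore fix $m'\in K$, and with it $\theta$ and $\Psi$, such that
$$
U_L\Psi(m')\leq Cn^{-1/2}.
$$

We now use the coupling to pass from $m'$ to all other states. We have $\|\Psi\|_\infty\leq C$ and, by~\eqref{eq:memory},
$$
\omega:=\osc_{L-1}\Psi\leq C(L^{-H}+\osc_t\Phi).
$$
Let $\delta>0$. We apply~\eqref{eq:A1} on $K\cup K_\delta$, at time $L$, to the functions $\Psi$ and $\Psi+\omega$, both divided by
the same constant. We obtain
$$
\sup_{K_\delta}U_L\Psi\leq C_\delta\big(n^{-1/2}+L^{-H}+\osc_t\Phi\big)+C\delta,
$$
where $C$ does not depend on $\delta$, and neither constant depends on $n$, $L$, $t$ or $\Phi$. By~\eqref{eq:cdfi},
$\|U_{L+1}\Psi\|_\infty\leq e^\lambda\sup_{K_\delta}U_L\Psi+C\delta$. Since $T-r\geq L+1$,
$$
|U_T\Phi-\theta\eta_T|\leq U_{T-r}\Psi\leq C\|U_{L+1}\Psi\|_\infty\leq C_\delta\big(n^{-1/2}+L^{-H}+\osc_t\Phi\big)+C\delta.
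$$
We get~\eqref{eq:contraction} by choosing first $\delta$ small, and then $n$ and $L$ large.

\medskip\noindent\textit{Step 5: conclusion.}\\
By~\eqref{eq:contraction},
$$
\Delta(T):=\sup_{\|\Phi\|_\cL\leq1}\,\min_{\theta\in\RR}\|U_T\Phi-\theta\eta_T\|_\infty\longrightarrow0\quad\text{as }T\to\infty.
$$
Let $\|\Phi\|_\cL\leq1$, and let $\theta$ realize the minimum. Applying $U_r$, we get
$\|U_{T+r}\Phi-\theta\eta_{T+r}\|_\infty\leq C\Delta(T)$ for all $r\geq0$. Since $\eta_t(x)$ is bounded below, the limit
$$
\alpha(\Phi):=\lim_{t\to\infty}U_t\Phi(x)/\eta_t(x)
$$
exists and $|\alpha(\Phi)-\theta|\leq C\Delta(T)$. Thus $\alpha$ is a positive linear form on $\cL$ with $\alpha(1)=1$, and
\begin{equation}
  \label{eq:ratio}
  \|U_T\Phi-\alpha(\Phi)\eta_T\|_\infty\leq C\Delta(T)\|\Phi\|_\cL.
\end{equation}
By Step~3, the functions $\eta_r$ are bounded in $\cL$. Hence $\|\eta_{T+r}-\alpha(\eta_r)\eta_T\|_\infty\leq C\Delta(T)$,
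uniformly in $r\geq0$. Since $\eta_T(x)$ stays between two positive constants, this forces $\alpha(\eta_r)=1$. So $\eta_T$ converges
uniformly to a function $\eta\in\cL$, which is positive by~\eqref{eq:A2}. By~\eqref{eq:ratio}, $U_T\Phi\to\alpha(\Phi)\eta$
uniformly. This implies $\alpha(\eta)=1$, $U_t\eta=\eta$ and $\alpha\circ U_t=\alpha$.

It remains to obtain the rate. Take $t_0$ as in~\eqref{eq:contraction} with $\varepsilon=1/4$. For $\|\Phi\|_\cL\leq1$ and $t\geq1$,
set $\Phi_i:=U_{i(t_0+t)}(\Phi-\alpha(\Phi)\eta)$. Then $\|\Phi_i\|_\cL\leq C$ and $\alpha(\Phi_i)=0$. By~\eqref{eq:contraction},
there is $\theta$ such that
$$
\|\Phi_{i+1}-\theta\eta_{t_0+t}\|_\infty\leq\tfrac14\|\Phi_i\|_\infty+Ct^{-H}.
$$
Applying $\alpha$, we see that $|\theta|$ obeys the same bound. Let $C_1:=\sup_r\|\eta_r\|_\infty$. Repeating this argument with
$\varepsilon=1/(2+2C_1)$ in place of $1/4$, and with the corresponding $t_0$, we obtain
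$$
\|\Phi_{i+1}\|_\infty\leq\tfrac12\|\Phi_i\|_\infty+Ct^{-H},\qquad\text{hence}\qquad\|\Phi_i\|_\infty\leq C(2^{-i}+t^{-H}).
$$
For large $T$, the choice $i=\lceil H\log_2T\rceil$ and $t=T/i-t_0$ gives~\eqref{eq:semigroup} at time $T$. For bounded $T$, it
follows from~\eqref{eq:A2}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Given $b$, the process $x+Z$ has law $\PP_x^b$. We first treat $b$ as a fixed function, and then we average over it.

Fix $\gamma>0$ such that $\sigma+\gamma<1/2$. For a smooth function $f:(0,\infty)\to\RR^d$, let
$$
N(f):=\sup_{t\leq1}t^{1-\sigma}|f(t)|+\max_{0\leq j\leq q}\,\sup_{t\geq1}\,t^{\sigma+\gamma+j}|f^{(j)}(t)|.
$$
By~\eqref{eq:size-b}, the seminorm $N(b)$ is a.s.\ finite. By Fernique's theorem, $\EE\,e^{cN(b)^2}<\infty$ for some $c>0$. If
$N(f)<\infty$, then $f$ is locally integrable, and $g*f$ is continuous and vanishes at $0$. So $\PP_x^f$ is well defined. For
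$t\geq1$, the function $f_t:=f(t+\cdot)$ is a drift, and
$$
\|f_t\|\leq t^{-\gamma}N(f).
$$
Under $\PP_x^f$, on $\{t<\tau\}$, the conditional law of the process after time $t$ given $\cF_t$ is $\PP_{\bX_t}^{f_t}$.

Fix $L\geq1$. Below, $G$ denotes any measurable function on $C([0,L],\RR^d)\times C([-L,0],\RR^d)$ with $|G|\leq1$. We write $G_T$
for its value at $(X|_{[0,L]},X_{T+\cdot}|_{[-L,0]})$, and we set $\overline G:=\int G(X|_{[0,L]},w|_{[-L,0]})\,\alpha(dw)$. For a
time $t_*\geq1$ to be chosen and for $T\geq t_*$, let
$$
\Xi_T(f,G):=e^{\lambda T+\frac12\int_{t_*}^T|f|^2}\;\EE_x^f[G_T;\,T<\tau].
$$

\medskip\noindent\textit{Step 1: convergence for a fixed function $f$.}\\
By the Markov property at time $t_*$, \eqref{eq:small-drift} and~\eqref{eq:A2},
\begin{equation}
  \label{eq:domination}
  |\Xi_T(f,G)|\leq\Xi_T(f,1)\leq\Theta(N(f)),\qquad\text{where}\quad\Theta(y):=Ce^{\lambda t_*}\exp\big(Ct_*^{-2\gamma}y^2\big).
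\end{equation}
Here $C$ does not depend on $t_*$. We fix $t_*$ so large that $\EE[\Theta(N(b))^2]<\infty$.

Let $T\geq t+2$ and $t\geq\max(t_*,L)$. We use the Markov property at time $t$, then~\eqref{eq:small-drift} to remove the drift
$f_t$, and then Theorem~\ref{thm:semigroup} with the first argument of $G$ frozen. This gives
\begin{multline*}
  \Big|\Xi_T(f,G)-e^{\lambda t+\frac12\int_{t_*}^t|f|^2}\,\EE_x^f\big[\overline G\,\eta(\bX_t);\,t<\tau\big]\Big|\\
  \leq C\,\Theta(N(f))\Big(\|f_t\|e^{C\|f_t\|^2}+L^H\Big(\frac{\log(T-t)}{T-t}\Big)^H\Big).
\end{multline*}
The second term on the left does not depend on $T$. The right-hand side is small when $t$ and $T-t$ are large. Hence, for every
$y>0$,
\begin{equation}
  \label{eq:frozen}
  \Xi_T(f,G)\xrightarrow[T\to\infty]{}\Xi_\infty(f,G)\quad\text{uniformly in $G$ and in $f$ such that $N(f)\leq y$},
\end{equation}
and the limit depends on $G$ only through $\overline G$.

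Let us check that $\Xi_\infty(f,1)>0$ whenever $N(f)<\infty$. For $m\in\cM$ and $\beta=f_{t_*}$, inequality~\eqref{eq:tail} gives
$$
\liminf_{T\to\infty}e^{\lambda T}\,\EE_m\Big[e^{\int_0^T\beta\cdot dW};\,T<\tau\Big]\geq e^{-y\|\beta\|}\big(\eta(m)-Ce^{-cy^2}\big),
$$
which is positive for large $y$. Moreover $\PP_x^f(t_*<\tau)>0$, by the support property of $R$. The claim follows from the Markov
property at time $t_*$, \eqref{eq:CM} and Fatou's lemma.

\medskip\noindent\textit{Step 2: averaging over $b$.}\\
Set
$$
z_T:=\EE\exp\Big(-\frac12\int_{t_*}^T|b|^2\Big),
$$
and let $\pi_T$ be the law of $b$ weighted by $z_T^{-1}\exp(-\frac12\int_{t_*}^T|b|^2)$. It is a centered Gaussian law. We realize
all the $\pi_T$ on one probability space, as laws of filtering errors. Let $W'$ be a further independent Brownian motion, and for
$T\in[t_*,\infty]$ let
$$
\cG_T:=\sigma\Big(W'_t-W'_{t_*}+\int_{t_*}^tb;\ t_*\leq t<T\Big),\qquad b^T:=b-\EE[b\mid\cG_T].
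$$
For finite $T$, Bayes' formula shows that the conditional law of $b$ given $\cG_T$ is $\pi_T$ weighted by the exponential of a
linear functional. It is therefore a translate of $\pi_T$, and $b^T$ has law $\pi_T$. Consequently, with $G_T$ evaluated on the path
$x+Z$,
\begin{equation}
  \label{eq:factorization}
  e^{\lambda T}\,\EE[G_T;\,T<\tau^Z]=z_T\;\EE\big[\Xi_T(b^T,G)\big].
\end{equation}
The process $b$ is the sum of $b^T$ and of an independent centered process. So Jensen's inequality gives
\begin{equation}
  \label{eq:ui}
  \EE[\Theta(N(b^T))^2]\leq\EE[\Theta(N(b))^2]<\infty,\quad\forall T\in[t_*,\infty].
\end{equation}

Next we show that, for every $S>0$,
\begin{equation}
  \label{eq:L2}
  \EE\int_0^S|b^T-b^\infty|^2\xrightarrow[T\to\infty]{}0.
\end{equation}
The coordinates are independent, so we may take $d=1$. The covariance of $b$ is $\rho_b(r,u)=(ru)^{-1/2}\rho(\log(r/u))$. The
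variable $\EE[b(r)\mid\cG_\infty]$ is the projection of $b(r)$ on the closure of the space of variables
$\int\varphi\,dW'+\int\varphi\,b$, where $\varphi\in L^2(t_*,\infty)$ has bounded support. Such a variable has variance at least
$\|\varphi\|_{L^2}^2$, and its covariance with $b(r)$ is $\int\varphi(u)\rho_b(r,u)\,du$. Hence
$$
\EE|b^T(r)-b^\infty(r)|^2\leq\EE\big|\EE[b(r)\mid\cG_\infty]\big|^2\leq\int_{t_*}^\infty\rho_b(r,u)^2\,du.
$$
The right-hand side is integrable over $r\in(0,S)$, because $\rho$ decays exponentially. The left-hand side tends to $0$ by
martingale convergence. So~\eqref{eq:L2} follows by dominated convergence.

By the Cameron--Martin formula, the laws of $X|_{[0,S]}$ under $\PP_x^f$ and $\PP_x^{f'}$ are at total variation distance at most
$C\|f-f'\|_{L^2(0,S)}$. Thus, for fixed $S\geq\max(t_*,L)$, \eqref{eq:L2} implies that $\Xi_S(b^T,G)-\Xi_S(b^\infty,G)\to0$ in
probability, uniformly in $G$. Now write
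\begin{multline*}
  \Xi_T(b^T,G)-\Xi_\infty(b^\infty,G)=\big(\Xi_T-\Xi_S\big)(b^T,G)\\
  +\big(\Xi_S(b^T,G)-\Xi_S(b^\infty,G)\big)+\big(\Xi_S-\Xi_\infty\big)(b^\infty,G).
\end{multline*}
By~\eqref{eq:ui}, the variables $N(b^T)$ are tight. By~\eqref{eq:frozen}, the first and third terms are therefore small in
probability when $T\geq S$ and $S$ is large. So the left-hand side tends to $0$ in probability. It is bounded in $L^2$
by~\eqref{eq:domination} and~\eqref{eq:ui}. We conclude that
\begin{equation}
  \label{eq:annealed}
  \EE\big[\Xi_T(b^T,G)\big]\xrightarrow[T\to\infty]{}\Lambda(G):=\EE\big[\Xi_\infty(b^\infty,G)\big]\quad\text{uniformly in }G.
\end{equation}
By Step~1, $0<\Lambda(1)<\infty$.

By~\eqref{eq:factorization} and~\eqref{eq:annealed}, $\EE[G_T\mid T<\tau^Z]$ converges to $\Lambda(G)/\Lambda(1)$, uniformly in $G$.
This is convergence in total variation to a probability measure. The limit depends on $G$ only through $\overline G$, so it is a
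product measure whose second factor is the marginal of $\alpha$. The first factors are consistent as $L$ varies, and they define
$\QQ_x$. This proves~(ii).

\medskip\noindent\textit{Step 3: the polynomial factor.}\\
We have shown that $\PP(T<\tau^Z)\sim\Lambda(1)\,z_T\,e^{-\lambda T}$, and it remains to estimate $z_T$. Let $\ell:=\log(T/t_*)$,
and let $\mathsf R_\ell$ be the operator on $L^2(0,\ell)$ with kernel $\rho(r-r')$. By Proposition~\ref{prop:Z}(i) and the
Karhunen--Lo\`eve expansion,
$$
z_T=\det(I+\mathsf R_\ell)^{-d/2}.
$$
We use the Kac--Akhiezer formula~\cite{kac,akhiezer} (see also~\cite[Ch.\,10]{bottcher-silbermann}) in the following special case.
If $\rho$ is even and belongs to the Schwartz class, and if $\widehat\rho\geq0$, then
$$
\det(I+\mathsf R_\ell)\,\exp\Big(-\frac{\ell}{2\pi}\int_\RR\log(1+\widehat\rho(\xi))\,d\xi\Big)
$$
converges to a limit in $(0,\infty)$ as $\ell\to\infty$. These assumptions hold by~\eqref{eq:spectral}. Let $J(a)$ denote the
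integral in the exponent. Then $J(0)=0$ and, by~\eqref{eq:spectral},
$$
J'(a)=\int_\RR\frac{\pi\sin2\pi a}{\cosh^2\pi\xi-\sin^2\pi a}\,d\xi=\int_\RR\frac{\sin2\pi a}{\cosh y+\cos2\pi a}\,dy=4\pi a.
$$
Hence $J(a)=2\pi a^2$ and $\det(I+\mathsf R_\ell)\sim Ce^{a^2\ell}$. Therefore $z_T\sim c\,T^{-da^2/2}$, which proves~(i). \qed

\end{document}
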